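\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\BA}{{\mathbb A}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\Ind}{{\mathrm{Ind}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ad}{{\mathrm{Ad}}}
\newcommand{\St}{{\mathrm{St}}}
\newcommand{\Sh}{{\mathrm{Sh}}}
\newcommand{\diag}{{\mathrm{diag}}}
\newcommand{\re}{{\mathrm{Re}\,}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

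\title[An inner product formula for Miyawaki lifts]{An inner product formula for Miyawaki lifts\\ and Ikeda's conjecture on central values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The inner product formula for kernels of Speh type: background and outline}

In this paper, we prove an analog of the Rallis inner product formula for the correspondence between symplectic groups whose kernel is a cusp form of Ikeda type. It expresses the norm of the lift of a cuspidal representation $\pi$ through $L(\nu+\frac12,\pi\times\tau)$, where $\tau$ is a cuspidal representation of $\mathrm{PGL}_2$. The formula holds over any number field and for every $\nu\geq0$, including the center $\nu=0$. For Siegel modular forms of level one, it proves Ikeda's conjectural formula for the Petersson norm of Miyawaki lifts, in all degrees.

\subsection{The program of Ginzburg and Soudry.}
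Ginzburg \cite{G03} defined a correspondence by restricting a residual representation $\Theta_{\Delta(\tau,\ell)}$ of $\Sp_{4\ell}(\BA)$ to a product of two symplectic groups. Ginzburg and Soudry \cite{GS24} asked for a theory of this correspondence parallel to that of the classical theta lift \cite{KR94}, \cite{GQT14}. In such a theory, the norm of the lift of $\pi$ should be a generalized doubling integral \cite{CFGK19} for $L(s,\pi\times\tau)$. They conjectured the two identities that would be needed: a Siegel--Weil formula for Eisenstein series induced from Speh representations, and a multiplicative property of the kernels. They also regularized the integral in the first identity.

\subsection{The conjectures of Ikeda and Atobe.}
The near equivalence class of $\Theta_{\Delta(\tau,\ell)}$ may contain cuspidal representations. The main examples are the Ikeda lifts \cite{Ik01}, \cite{IY20}. With these as kernels, the correspondence is the Miyawaki lifting of \cite{Ik06}, which we now recall.

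Let $r\geq1$, $\nu\geq0$, and let $\ell=k+r+\nu$ be even. Let $f\in S_{2k}(\SL_2(\BZ))$ be a normalized Hecke eigenform, and $h$ a corresponding form in Kohnen's plus space. Let $\CF$ be the Ikeda lift of $h$, of degree $2r+2\nu$ and weight $\ell$. For a cuspidal Hecke eigenform $g$ of degree $r$, weight $\ell$ and level one, put
$$
\CF_g(Z)=\int_{\Sp_{2r}(\BZ)\backslash\mathfrak H_r}\CF\begin{pmatrix}Z'&\\&Z\end{pmatrix}\overline{g(Z')}\,(\det\mathrm{Im}Z')^\ell\, d\mu(Z'),\qquad Z\in\mathfrak H_{r+2\nu}.
$$
Here $d\mu=(\det Y)^{-d-1}dXdY$ in degree $d$. Petersson products of Siegel forms are taken with $d\mu$ over a fundamental domain. (Ikeda uses $\overline{g(-\bar Z)}$ in place of $g$, which has the same norm and eigenvalues.) Let $\Gamma_\BC(s)=2(2\pi)^{-s}\Gamma(s)$, and
\begin{gather*}
\tilde\xi(s)=\Gamma_\BC(s)\zeta(s),\quad \Lambda(s,f)=\Gamma_\BC(s)L(s,f),\quad \tilde\Lambda(s,\Ad f)=\Gamma_\BC(s)\Gamma_\BC(s+2k-1)L(s,\Ad f),\\
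\Lambda(s,\St(g)\otimes f)=\Gamma_\BC(s)\prod_{i=1}^r\Gamma_\BC(s+\ell-i)\Gamma_\BC(s+\ell-2k+1-i)\cdot L(s,\St(g)\otimes f).
\end{gather*}
The last function has its center at $s=k$. Conjecture 5.1 of \cite{Ik06} states that, for an integer $\alpha$ depending only on $k,r,\nu$,
\begin{equation}\label{ikeda}
\frac{\la\CF_g,\CF_g\ra}{\la g,g\ra\la h,h\ra}=2^\alpha\,\frac{\Lambda(k+\nu,\St(g)\otimes f)}{\tilde\Lambda(1,\Ad f)}\prod_{i=1}^{\nu}\tilde\Lambda(2i-1,\Ad f)\,\tilde\xi(2i).
\end{equation}
Ichino \cite{Ic05} proved it for $r=1$, $\nu=0$. The case $r=0$, that is, the norm of $\CF$ itself, is due to Kohnen--Skoruppa \cite{KS89} and Katsurada--Kawamura \cite{KK15}. Ibukiyama, Katsurada and Kojima \cite{IKK23} proved a weak version and verified some cases. Ito \cite{It23} rewrote the conjecture with local integrals, in the style of the refined Gan--Gross--Prasad conjecture; our Theorem \ref{main} is a formula of that kind. Atobe \cite{A20} conjectured a non-vanishing criterion over totally real fields, and related it to the Gan--Gross--Prasad conjecture.

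\subsection{Outline.}
We follow the plan of \cite{GS24}, and our Siegel--Weil section is the one proposed there. The Eisenstein series involved may have poles at $s=1,\dots,r$, and we must evaluate it at $s=\nu$. Thus the main difficulty is the range $0\leq\nu\leq r$. There, comparison of constant terms, as in \cite{KR88}, leaves a square-integrable error that cannot be excluded by its Hecke eigenvalues alone.

We therefore build a tower of residual representations over the cuspidal kernel, and climb it until the Eisenstein series lies on the unitary axis. At that level the error vanishes, since it would otherwise produce a double pole of a square-integrable residue. We then descend by constant terms, in the spirit of \cite{GQT14}. Finally, two Fourier expansions of one function identify the ramified doubling integrals with integrals of matrix coefficients. Arthur's classification is not used. We treat cuspidal kernels of even rank only. Residual kernels and metaplectic kernels are not considered.

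\subsection{Notation.}
Let $F$ be a number field, $\BA$ its adeles, and $\psi$ a nontrivial character of $F\backslash\BA$. We write $[H]=H(F)\backslash H(\BA)$. Adelic groups carry Tamagawa measures, $F_v$ carries the self-dual measure, and $\la\,,\ra$ is the Petersson product. Induction is normalized. Let $\tau$ be an irreducible cuspidal representation of $\GL_2(\BA)$ with trivial central character, and $\Delta(\tau,a)$ its Speh representation of $\GL_{2a}(\BA)$. Let $\vartheta_v\in[0,\frac12)$ be the exponent of $\tau_v$; it is $0$ when $\tau_v$ is tempered.

The finite set $S$ contains the archimedean places. For $v\notin S$, the character $\psi_v$ has conductor $\mathcal O_v$ and $\tau_v=\chi_v\times\chi_v^{-1}$ is unramified. All symplectic spaces have standard integral structures, and $K^S$ denotes the group of integral points outside $S$. An irreducible automorphic representation of $\Sp_{2N}(\BA)$ is \emph{of type $\tau$} if, for $v\notin S$, its local factor is the unramified constituent of the representation $\Ind(\chi_v\circ\det)$ induced from the Siegel parabolic subgroup.

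Identify the Lie algebra of a symplectic group with the symmetric square of its space, by $(a\cdot b)x=\la x,a\ra b+\la x,b\ra a$. For an isotropic subspace $A$, let $U_A$ be the unipotent radical of its stabilizer. We write $A\cdot B$ for the part of $U_A$ given by the elements $a\cdot b$. The characters of $[U_A]$ are
$$
\psi_y(\exp(a\cdot x))=\psi(\la x,y(a)\ra),\qquad y\in\Hom(A,A^\perp/A).
$$
The $\psi_y$-coefficient of a function $\Theta$ is denoted $\Theta^{A,y}$, and $\Theta^A=\Theta^{A,0}$. If $p$ is rational and stabilizes $A$, then $\Theta^{A,p^{-1}y}(x)=\Theta^{A,y}(px)$.

Let $\rho_j(s)$ be the representation of $\Sp_{4j}(\BA)$ induced from $\Delta(\tau,j)|\det|^s$. Eisenstein series are denoted $\CE(f_s)$.

Fix an orthogonal sum $V=V_1\oplus V_2$ of symplectic spaces of dimensions $2r$ and $2n$, where $n=r+2\nu$ and $\nu\geq0$ is an integer. Put $m=n+r$ and $G=\Sp(V_1)$. Let $\pi$ be an irreducible cuspidal representation of $G(\BA)$, unramified outside $S$. The measure on $G(F_S)$ is the one whose product with the measure giving $K^S$ volume $1$ is the Tamagawa measure.

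\subsection{The generalized doubling integrals.}
Let $W^\pm$ be copies of $V_1$, with its form multiplied by $\pm1$. Let $E$ be a third copy of the vector space $V_1$, and $y_0:E\to W^-$ the identification. Put
$$
\mathbb W=E\oplus W^-\oplus W^+\oplus E^*,\qquad D=\{w^-+w^+:w\in V_1\},\qquad L_0=D\oplus E^*,
$$
with $E,E^*$ isotropic and in duality. The element $(g_1,g_2)\in G\times G$ acts by $g_1$ on $E,E^*,W^-$, and by $g_2$ on $W^+$. Realize $\rho_{2r}(s)$ on $\Sp(\mathbb W)$ using the Lagrangian $L_0$. For a section $f_s$, let $f_s^{\Sh}$ be its $\psi_{y_0}$-coefficient along $E\cdot D$. This is a Shalika coefficient of $\Delta(\tau,2r)$. It is nonzero, Eulerian, and invariant under the diagonal $\SL_{2r}(\BA)$ \cite{CFGK19}, \cite{CFGK21}. For $g\in G(F_S)$, put
\begin{equation}\label{W}
\CW(f_s,g)=\int_{(E\cdot D\backslash U_E)(F_S)}f_s^{\Sh}(u(1,g))\psi_{y_0}^{-1}(u)\,du .
\end{equation}
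We use Theorems 1 and 29 of \cite{CFGK19} in the following form. If $f_s$ and $\varphi_1,\varphi_2\in\pi$ are fixed by $K^S$, and $\re s$ is large, then
\begin{multline}\label{doubling}
\int_{[G\times G]}\CE(f_s)^{E,y_0}(g_1,g_2)\varphi_2(g_1)\overline{\varphi_1(g_2)}\,dg_1dg_2\\
=\frac{L^S(s+\frac12,\pi\times\tau)}{b^S(s)}\int_{G(F_S)}\CW(f_s,g)\overline{\la\pi(g)\varphi_1,\varphi_2\ra}\,dg,
\end{multline}
where
$$
b^S(s)=L^S(s+r+\tfrac12,\tau)\prod_{i=1}^r\zeta^S(2s+2i)L^S(2s+2i-1,\tau,\Ad).
$$
Note that $b^S(\nu)$ is finite and nonzero.

\section{Statement of the main theorems}

Let $\Sigma$ be an irreducible \emph{cuspidal} representation of $\Sp(V)(\BA)$ of type $\tau$. We make no assumption on $L(\frac12,\tau)$, nor on $\Sigma_v$ for $v\in S$. For $\theta\in\Sigma$, $\varphi\in\pi$ and $h\in\Sp(V_2)(\BA)$, put
$$
T(\theta,\varphi)(h)=\int_{[G]}\theta(g,h)\overline{\varphi(g)}\,dg .
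$$
This function is rapidly decreasing. Let $\Xi$ be the Harish-Chandra function of $G(F_v)$. If $g$ has Cartan coordinates $|t_1|\geq\dots\geq|t_r|\geq1$, put $d(g)=|t_1\cdots t_r|$. We assume:
\begin{equation}\label{hyp}
\text{for } v\in S,\text{ the matrix coefficients of }\pi_v\text{ are }O(\Xi\, d^{\,e_v})\text{ for some }e_v<\nu+\tfrac12-\vartheta_v .
\end{equation}
This holds if $\pi_v$ is tempered for $v\in S$. Nothing is assumed outside $S$. Put $\kappa=2$ if $\nu=0$, and $\kappa=1$ if $\nu>0$.

\begin{thm}[Inner product formula]\label{main}
Assume \eqref{hyp}. For $K$-finite, $K^S$-fixed vectors $\theta_i\in\Sigma$, $\varphi_i\in\pi$, the integral
$$
Z_S=\int_{G(F_S)}\la\Sigma(g)\theta_1,\theta_2\ra\,\overline{\la\pi(g)\varphi_1,\varphi_2\ra}\,dg
$$
converges absolutely. If $Z_S$ is not identically zero, then $L^S(s,\pi\times\tau)$ is holomorphic at $\nu+\frac12$. Whenever it is holomorphic there,
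\begin{equation}\label{rallis}
\la T(\theta_1,\varphi_1),T(\theta_2,\varphi_2)\ra=\frac1\kappa\prod_{i=n+1}^m\zeta^S(2i)\cdot\frac{L^S(\nu+\frac12,\pi\times\tau)}{b^S(\nu)}\cdot Z_S .
\end{equation}
\end{thm}

\begin{thm}\label{classical}
In the notation of Section 1.2, for all $r\geq1$, $\nu\geq0$, and every eigenform $g$,
\begin{equation}\label{explicit}
\frac{\la\CF_g,\CF_g\ra}{\la\CF,\CF\ra\la g,g\ra}=\frac{2^{1+r-rn}}{\kappa}\cdot\frac{\Lambda(k+\nu,\St(g)\otimes f)}{\Lambda(\ell,f)\prod_{i=\nu+1}^{\nu+r}\tilde\Lambda(2i-1,\Ad f)\,\tilde\xi(2i)} .
\end{equation}
Consequently, Ikeda's conjecture \eqref{ikeda} holds. In particular, $\CF_g\neq0$ if and only if $L(k+\nu,\St(g)\otimes f)\neq0$. For $\nu=0$, this is the central value.
\end{thm}

The next theorem is Atobe's non-vanishing conjecture for tempered $\pi$ and even $n+r$. This includes the case $n=r$ in every rank. (Our $\tau$ is the twist of Atobe's by $\chi_{-1}^{m/2}$.)

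\begin{thm}\label{nonvan}
Let $F$ be totally real, and let $\Sigma$ be the Ikeda--Yamana lift of a holomorphic $\tau$ which is a principal series at all finite places. Let $\pi$ be tempered at all places, and holomorphic of the same scalar weights as $\Sigma$. If $n>r$, the lift of $\pi$ is nonzero. If $n=r$, it is nonzero if and only if $L^S(\frac12,\pi\times\tau)\neq0$.
\end{thm}

These results rest on a Siegel--Weil formula. In Section 3 we construct residual representations $\Sigma_j$ of $\Sp(\mathbb W_j\oplus V)(\BA)$, $\dim\mathbb W_j=4j$, with $\Sigma_0=\Sigma$. Let $L$ be a Lagrangian of $\mathbb W_j$. For $\Theta\in\Sigma_j$, $\theta\in\Sigma$ and $x\in\Sp(\mathbb W_j)(\BA)$, put
$$
I(\Theta,\theta)(x)=\int_{[\Sp(V)]}\Theta(x,h)\overline{\theta(h)}\,dh,\qquad
\Phi(\Theta,\theta)(x)=\int_{[\Sp(V)]}\Theta^L(x,h)\overline{\theta(h)}\,dh .
$$
Both integrals converge, since $\theta$ is cuspidal. We will see that $\Phi(\Theta,\theta)\in\rho_j(s_j)$, where $s_j=\frac{m-j}2$.

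\begin{thm}[Siegel--Weil formula]\label{SW}
Let $1\leq j\leq m$, and let $\Theta,\theta$ be $K$-finite and $K^S$-fixed. There is a $K$-finite, $K^S$-fixed section $f_s$ of $\rho_j(s)$, holomorphic near $s_j$, with $f_{s_j}=\Phi(\Theta,\theta)$, such that $\CE(f_s)$ is holomorphic at $s_j$ and
$$
\CE(f_s)\big|_{s=s_j}=\begin{cases}I(\Theta,\theta),&j<m,\\ 2I(\Theta,\theta),&j=m.\end{cases}
$$
\end{thm}

\section{A tower of residual representations}

We start with the smallness of representations of type $\tau$; compare \cite[Section 4]{GS24}.

\begin{lem}\label{small}
Let $\Theta$ lie in a representation of type $\tau$. Let $y\in\Hom(A,A^\perp/A)$ have image $L/A$. Then $\Theta^{A,y}=0$ unless $L$ is isotropic. If $L$ is isotropic, $\Theta^{A,y}$ is left invariant under $U_L(\BA)$.
\end{lem}

\begin{proof}
Take $v\notin S$, and let $J$ be the Jacquet module of $\Ind(\chi_v\circ\det)$ with respect to $(U_A,\psi_y)$. By exactness and strong approximation for $U_L$, it suffices to show that $J=0$ in the first case, and that $U_L(F_v)$ acts trivially on $J$ in the second.

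Stratify the Lagrangians $\Lambda$ by $\dim(\Lambda\cap A)$. A stratum is fibered over the pairs $(\Lambda\cap A,\Lambda')$, where $\Lambda'$ is the image of $\Lambda\cap A^\perp$ in $A^\perp/A$. The fibers are the $U_A$-orbits. The stabilizer of $\Lambda$ contains $A\cdot(\Lambda\cap A^\perp)$. Hence a fiber contributes to $J$ only if $L/A$ is orthogonal to $\Lambda'$, that is, $L/A\subset\Lambda'$. In that case $L$ is isotropic and $U_L$ preserves the fiber. Moreover, $U_L$ is generated by $U_L\cap U_A$, on which $\psi_y=1$, and by a unipotent subgroup of a Levi factor adapted to $\Lambda$, which fixes $\Lambda$. Thus $U_L(F_v)$ acts trivially on each graded piece of $J$. Being a union of compact groups, it acts trivially on $J$.
\end{proof}

Call an automorphic form on $\Sp_{2N}(\BA)$ \emph{$\tau$-supported} if its cuspidal components belong, up to logarithmic factors, to representations
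$$
\tau|\det|^{x_1}\otimes\dots\otimes\tau|\det|^{x_a}\otimes\sigma,
$$
with $a\geq0$, $x_i$ real, and $\sigma$ cuspidal. Call the exponent $(x_1,\dots,x_a)$ \emph{negative} if $x_1+\dots+x_i<0$ for $1\leq i\leq a$. By Langlands' criterion \cite[I.4.11]{MW95}, the form is square-integrable if and only if all its exponents are negative.

\begin{lem}\label{pole}
Let $\Pi$ be an irreducible, square-integrable, $\tau$-supported representation of $\Sp_{2N}(\BA)$, unramified outside $S$. Let $s_1>0$ be such that all entries of its exponents lie in $(-s_1,s_1-1)$. Then the Eisenstein series induced from $\tau|\det|^s\otimes\Pi$ have at most a simple pole at $s_1$, with square-integrable residues. The order of the pole at $s_1$ of
$$
c(s)=\frac{L^S(s,\Pi\times\tau)\,\zeta^S(2s)}{L^S(s+1,\Pi\times\tau)\,\zeta^S(2s+1)}
$$
is at most that of $\CE(f_s)$, for some $K^S$-fixed holomorphic section $f_s$.
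\end{lem}

\begin{proof}
The exponents of $\CE(f_s)$ are obtained by inserting $s$ or $-s$ into an exponent of $\Pi$. The terms with $+s$ involve only intertwining operators of $\GL_4$, at the points $s-x_i$. They are holomorphic at $s_1$, because $s_1-x_i>1$ \cite{MW89}. The other terms have negative exponents at $s_1$. Hence all polar coefficients $\CE_{-i}$ of $\CE(f_s)$ at $s_1$ are square-integrable.

The Casimir operator $\Omega$ at one archimedean place acts on $\CE(f_s)$ by $\omega(s)=\alpha s^2+\gamma$, with $\alpha\neq0$. If the pole has order $p\geq2$, then
$$
(\Omega-\omega(s_1))\CE_{-p}=0,\qquad(\Omega-\omega(s_1))\CE_{-p+1}=2\alpha s_1\CE_{-p}\neq0 .
$$
This is impossible, since $\Omega$ is symmetric on square-integrable automorphic forms.

Consider the constant term along $\GL_2\times\Sp_{2N}$. The term $M(s)f_s$ has central exponent $-s$. The other terms have central exponent $s$ or $x_1$, so they cannot cancel it at $s_1$. Now $M(s)$ is $c(s)$ times the local operators at $S$, and these do not vanish identically at any point. The last assertion follows.
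\end{proof}

The following corollary replaces the classification of the discrete spectrum in our argument.

\begin{cor}\label{none}
Let $B$ be a $K^S$-fixed, $\tau$-supported automorphic form on $\Sp_{4m}(\BA)$. Suppose that its exponents are negative, with entries in $(-\frac{m+1}2,\frac{m-1}2)$. Suppose that, outside $S$, it is a generalized Hecke eigenfunction with the Satake parameters of $\rho_m(0)$. Then $B=0$.
\end{cor}

\begin{proof}
Otherwise, let $\Pi$ be an irreducible summand of the square-integrable representation generated by $B$. Then
$$
c(s)=\frac{L^S(s,\tau)\zeta^S(2s)}{L^S(s+1,\tau)\zeta^S(2s+1)}\left(\frac{L^S(s-\frac{m-1}2,\tau\times\tau)}{L^S(s+\frac{m+1}2,\tau\times\tau)}\right)^2
$$
has a double pole at $s_1=\frac{m+1}2$. This contradicts Lemma \ref{pole}.
\end{proof}

\begin{prop}\label{tower}
There are irreducible square-integrable representations $\Sigma_j$ of $\Sp_{2N}(\BA)$, $N=m+2j$, of type $\tau$, with $\Sigma_0=\Sigma$ and the following property. The constant term along $U_A$ vanishes on $\Sigma_j$ unless $\dim A=2a$ with $a\leq j$. In that case, it embeds $\Sigma_j$ in
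$$
\Ind\big(\Delta(\tau,a)|\det|^{-\frac{N-a}2}\otimes\Sigma_{j-a}\big).
$$
\end{prop}

\begin{proof}
Suppose that $\Sigma_j$ is constructed, with the single exponent $(-\frac{N-1}2,\dots,-\frac{m+1}2)$ and with $\sigma=\Sigma$. Apply Lemma \ref{pole} with $s_1=\frac{N+1}2$. Here $c(s)$ has a simple pole, coming from $L^S(s-\frac{N-1}2,\tau\times\tau)$. Let $\Sigma_{j+1}$ be an irreducible summand of the representation generated by a nonzero $K^S$-fixed residue. Its Satake parameters show that it is of type $\tau$.

Every Borel exponent of $\Ind(\chi_v\circ\det)$ on $\Sp_{2N+4}(F_v)$ begins with $\chi_v^{\pm1}|\cdot|^{-s_1}$. Therefore every exponent of $\Sigma_{j+1}$ begins with $-s_1$. Thus only the residue of $M(s)f_s$ survives in its constant term along $\GL_2\times\Sp_{2N}$. This residue lies in $\Ind(\tau|\det|^{-s_1}\otimes\Sigma_j)$, and the induction continues.

The vanishing assertion follows from the cuspidal support. When $\dim A=2a$, the $\GL_{2a}$-part of the constant term has cuspidal support $\tau^{\otimes a}$. After the indicated twist, its only exponent is $(\frac{1-a}2,\dots,\frac{a-1}2)$. So it is square-integrable, and it lies in $\Delta(\tau,a)$ by \cite{MW89}.
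\end{proof}

\section{Proof of Theorem \ref{SW}: the Siegel--Weil formula}

\begin{lem}\label{ct}
For $\Theta\in\Sigma_j$ and an isotropic $A\subset\mathbb W_j$,
$$
I(\Theta,\theta)^A(x)=\int_{[\Sp(V)]}\Theta^A(x,h)\overline{\theta(h)}\,dh .
$$
\end{lem}

\begin{proof}
The constant term of $\Theta$ along $U_A\cap\Sp(\mathbb W_j)$ is $\sum_{y:A\to V}\Theta^{A,y}$. By Lemma \ref{small}, only those $y$ with isotropic image $Y$ occur. For $Y\neq0$, the sum of the terms with image $Y$ is left invariant under the rational stabilizer of $Y$ in $\Sp(V)$, and under the adelic points of its unipotent radical. After unfolding, these terms contribute zero, because $\theta$ is cuspidal.
\end{proof}

By Proposition \ref{tower}, this constant term vanishes unless $\dim A=2a$. It then lies in the representation induced from the product of $\Delta(\tau,a)|\det|^{(m-2j+a)/2}$ and the space of integrals $I$ of level $j-a$. The shift by $m$ in the exponent comes from the modulus characters. For $a=j$ we get $\Phi(\Theta,\theta)\in\rho_j(s_j)$.

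Now let $j=m$. Write $H=\Sp_{4m}$, $I=I(\Theta,\theta)$, $\Phi=\Phi(\Theta,\theta)\in\rho_m(0)$, and
$$
x_i=i-\tfrac{m+1}2,\qquad1\leq i\leq m .
$$
We use the duality of spherical Hecke algebras in \cite[Section 3]{GS24}. It says that, on the vectors of $\Ind(\chi_v\circ\det)$ fixed by both maximal compact subgroups, the Hecke algebra of $H(F_v)$ acts through that of $\Sp(V)(F_v)$. On Satake parameters, the map adjoins the characters $\chi_v|\cdot|^{x_i}$, $1\leq i\leq m$. Hence, outside $S$, $I$ is a Hecke eigenfunction with the parameters of $\rho_m(0)$. We only need it to be a generalized eigenfunction.

\begin{prop}\label{auto}
The function $I$ is an automorphic form, and its only cuspidal component is that of $\Phi$.
\end{prop}

\begin{proof}
The function $I$ is $K$-finite and of uniform moderate growth. Decompose it as $\sum_{\mathfrak X}I_{\mathfrak X}$ according to cuspidal data \cite[\S2.9]{BPCZ22}. By Lemma \ref{ct}, only data $\mathfrak X=\tau^{\otimes a}\otimes\sigma$ occur, each with the single exponent $(x_1,\dots,x_a)$. The cuspidal component of $I_{\mathfrak X}$ is killed by an ideal of finite codimension in the center of the enveloping algebra. A function of uniform moderate growth with no cuspidal components is zero \cite[I.3.7]{MW95}. So this ideal kills $I_{\mathfrak X}$, which is therefore an automorphic form. For $a<m$, the exponent $(x_1,\dots,x_a)$ is negative, and $I_{\mathfrak X}=0$ by Corollary \ref{none}.
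\end{proof}

Let $M(s):\rho_m(s)\to\rho_m(-s)$ be the intertwining operator. By Langlands' theory, $M(s)$ and the Eisenstein series are holomorphic at $0$, and $M(0)$ is a unitary involution. For $\Psi\in\rho_m(0)$, let $\Psi_s$ be the standard section through $\Psi$. The cuspidal component of $\CE(\Psi_s)$ is the sum of those of $\Psi_s$ and $M(s)\Psi_s$, and a remainder. At $s=0$, the exponents of the remainder are shuffles of
\begin{equation}\label{shuffle}
(x_1,\dots,x_p)\quad\text{and}\quad(x_1,\dots,x_{m-p}),\qquad0<p<m .
\end{equation}
These are negative, with entries in $[-\frac{m-1}2,\frac{m-3}2]$.

\begin{prop}\label{boundary}
We have $M(0)\Phi=\Phi$ and $\CE(\Phi_s)|_{s=0}=2I$.
\end{prop}

\begin{proof}
The first assertion is a Maass--Selberg relation. We use the regularized inner product of automorphic forms, that is, the regularized period of $H\times H$ over the diagonal \cite{JLR99}, \cite{Z22}:
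$$
\la B,B'\ra^*=\sum_Q\int^{\#}_{Q(F)U_Q(\BA)\backslash H(\BA)}\Lambda^{T,Q}(B_Q\otimes\overline{B'_Q})(x)\,\tau_Q(H_Q(x)-T)\,dx .
$$
Here $Q$ runs over the standard parabolic subgroups, $\Lambda^{T,Q}$ is truncation on the Levi part, and $\tau_Q$ is the characteristic function of the positive chamber. The integral of an exponential polynomial over the chamber is defined by analytic continuation. The pairing is defined when no exponent of $B_Q\overline{B'_Q}$ vanishes on an edge of the chamber. It is invariant under the finite adeles. For small generic $s$, the forms $I$ and $\CE(\Psi_{\bar s})$ have different Hecke eigenvalues. Hence $\la I,\CE(\Psi_{\bar s})\ra^*=0$.

Take the residue at $s=0$. Let $P$ be the Siegel parabolic subgroup. The terms with $Q\not\subset P$, and the terms involving the remainder \eqref{shuffle}, have exponents that are strictly negative on the chamber. They converge absolutely near $s=0$ and have no pole.

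In the other terms, $Q\subset P$, and $\Phi_Q$ is paired with $(\Psi_{\bar s})_Q$ or with $(M(\bar s)\Psi_{\bar s})_Q$. Integrate first over the center of the Levi part of $P$. This is an integral of $e^{\pm st}$ over a half-line $t>t_0$, so its residue is $\mp1$, whatever $t_0$ is. The remaining integrals converge absolutely. Their sum over $Q\subset P$ is the regularized inner product on $\GL_{2m}$, integrated over $K$. Since $\Delta(\tau,m)$ is square-integrable, this is the usual inner product of $\rho_m(0)$. We obtain
$$
\la\Phi,\Psi\ra=\la\Phi,M(0)\Psi\ra\qquad\text{for all }\Psi,
$$
and so $M(0)\Phi=\Phi$.

By Proposition \ref{auto}, all exponents of $\CE(\Phi_s)|_{s=0}-2I$ are now among \eqref{shuffle}. This form vanishes by Corollary \ref{none}.
\end{proof}

This proves Theorem \ref{SW} for $j=m$. Let $1\leq j<m$ and $a=m-j$. Keep the notation above, and put
$$
\phi_s=\tfrac12\big(\Phi_s+M(-s)\Phi_{-s}\big).
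$$
Then $\phi_0=\Phi$ and $M(s)\phi_s=\phi_{-s}$. By the functional equation, $\CE(\phi_s)$ is even in $s$. Its constant term along $\GL_{2a}\times\Sp_{4j}$ is a sum of terms $R_{p,q}(s)$, with $p+q=a$. On the center of $\GL_{2a}$, the term $R_{p,q}(s)$ has exponent proportional to
$$
(p-q)s+\sum_{i\leq p}x_i+\sum_{i\leq q}x_i .
$$
The term $R(s)=R_{a,0}(s)$ is the Eisenstein series on $\Sp_{4j}$ of the constant term of $\phi_s$ along $\GL_{2a}\times\GL_{2j}$. That constant term is a section of $\rho_j(s+s_j)$, with values in a twist of $\Delta(\tau,a)$.

Evenness gives $R_{0,a}(s)=R(-s)$. At $s=0$, the terms with $pq\neq0$ have a strictly smaller central exponent than these two. By Lemma \ref{ct} and Proposition \ref{boundary}, $R(s)+R(-s)$ is therefore holomorphic at $0$, and its value there is twice the constant term of $I$.

Write $R(s)=\sum R_is^i$. After removing a fixed character and rescaling, a central element $t>0$ multiplies $R(s)$ by $t^s$. On translating by $t$, the value of $R(s)+R(-s)$ at $0$ thus becomes
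$$
2\sum_{i\geq0}R_{-i}\,\frac{(\log t)^i}{i!}.
$$
The constant term of $I$ has no logarithms, so $R_{-i}=0$ for $i>0$. Hence $R(s)$ is holomorphic at $0$, and $R(0)$ is the constant term of $I$.

Finally, evaluate at a point of $\GL_{2a}(\BA)$. For a suitable point, $\Theta\mapsto\Theta^A$ gives a nonzero equivariant map from $\Sigma_m^{K^S}$ to $\Sigma_j^{K^S}$. By irreducibility, it is onto on $K$-finite vectors. Lemma \ref{ct} and transitivity of constant terms now give Theorem \ref{SW}. \qed

\section{Estimates for the local doubling integrals}

Fix $v\in S$ and drop it from the notation. Put $c=2r$, and let $0<\eta<\frac12-\vartheta$. Let $\Xi_c$ be the Harish-Chandra function of $\GL_c$. At archimedean places, the implied constants below are bounded by continuous seminorms of the vectors. The estimates therefore pass to $F_S$.

\begin{lem}\label{shalika}
Let $W(a)$ be the value at $\diag(a,I_c)$ of a function in the Shalika model of $\Delta(\tau,c)$. Then $W(a)\ll\Xi_c(a)|\det a|^\eta$.
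\end{lem}

\begin{proof}
We first prove a weighted $L^2$ bound, in the manner of \cite{LM20}. Embed $\Delta(\tau,c)$ in the representation induced from $\tau|\det|^{\frac{1-c}2}\otimes\dots\otimes\tau|\det|^{\frac{c-1}2}$. View its vectors $f$ as scalar functions, through the Whittaker functionals. Let $\omega$ be the permutation matrix interlacing the two halves of the basis. Let $Y$ be the space of strictly lower triangular $c\times c$ matrices, and $n(y)=\left(\begin{smallmatrix}I&y\\&I\end{smallmatrix}\right)$.

The Shalika functional, which is unique up to a scalar, is $\int_Yf(\omega n(y))dy$; see \cite[\S3.2]{CFGK21} and \cite[Section 6]{GS24}. The integrand is a Schwartz function, by root exchange starting from the last row of $y$. For $u$ upper unipotent,
$$
W(ua)=\int_Yf(\omega n(y)\diag(a,I))\psi^{-1}(\mathrm{tr}\,uy)\,dy .
$$
Apply Plancherel's formula in $u$ and the Iwasawa decomposition. This gives
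$$
\int_{\GL_c}|W(a)|^2|\det a|^\sigma da=\int\big|f(\omega\,\diag(t,I)n(y)\diag(k,I))\big|^2\,\delta_B^{-1}(t)\prod_i|t_i|^{i-1+\sigma}\,dy\,d^*t\,dk .
$$
Let $\diag(d_1,\dots,d_{2c})$ be the diagonal Iwasawa component of $\omega n(y)\omega^{-1}$. The integrand is
$$
\ll\prod_{i=1}^c|d_{2i-1}d_{2i}|^{c+1-2i}\,|t_i|^{i-1+\sigma}\,\xi(t_id_{2i-1}/d_{2i})^2 .
$$
Here $\xi(t)$ bounds the Whittaker functions of $\tau$: it decreases rapidly at infinity, and it is $O(|t|^{\frac12-\vartheta-\epsilon})$ near $0$. For $\sigma>2\vartheta-1$, the $t$-integral converges. What remains is
$$
\int_Y\prod_p|d_p|^{\lambda_p+\rho_p}dy,\qquad\lambda_{2i}=-\lambda_{2i-1}=i+\sigma-\tfrac12,\quad\rho_p=c+\tfrac12-p .
$$
This is a Gindikin--Karpelevich integral, for the roots $e_{2i}-e_{2i'-1}$ with $i<i'$. It converges, since $\lambda_{2i}-\lambda_{2i'-1}=i+i'-1+2\sigma>0$.

Take $\sigma=-2\eta$. The diagonal $\GL_c$ acts on the Shalika functional by a unitary character. So left and right translates and derivatives of $W$ are functions of the same kind. Apply Sobolev's inequality to $(b_1,b_2)\mapsto W(b_1ab_2)$ near the identity. For dominant diagonal $a$, it gives $W(a)|\det a|^{-\eta}\ll\delta_B^{-1/2}(a)\leq\Xi_c(a)$.
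\end{proof}

For $b\in E\otimes((W^-\oplus W^+)/D)$, let $n(b)\in U_E$ be a lift of $b$. Write \eqref{W} as the iterated integral
\begin{equation}\label{iter}
\CW(f_s,g)=\int\beta_s(n(b)(1,g))\,\psi_{y_0}^{-1}(n(b))\,db,\qquad\beta_s(x)=\int_{E\cdot E}f_s^{\Sh}(zx)\,dz .
\end{equation}

\begin{prop}\label{estimate}
Each integral in \eqref{iter} converges absolutely for $\re s\geq-\frac12$, locally uniformly in $s$. In an open set containing $\{\re s>0\}\cup\{0\}$, we have, locally uniformly,
$$
\CW(f_s,g)\ll\Xi(g)\,d(g)^{-\re s-\eta}.
$$
\end{prop}

\begin{proof}
Put $\sigma=\re s$. Use the Iwasawa decomposition for the flag $D\subset L_0$, and let $a_1\in\GL(D)$, $a_2\in\GL(E^*)$ be the Levi components of $x$. By Lemma \ref{shalika}, $f_s^{\Sh}(x)$ is bounded by a multiple of
$$
\mathfrak f(x)=|\det a_1|^{\sigma+c+\frac12+\eta}\,|\det a_2|^{\sigma+c+\frac12-\eta}\,\Xi_c(a_2^{-1}a_1).
$$
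This function is the spherical vector of an induced representation, composed with the invariant pairing on the inducing data. The inducing data are tempered, twisted by the exponents
$$
\mu_1=\sigma+\eta-\tfrac c2,\qquad\mu_2=\sigma-\eta+\tfrac c2 .
$$

\emph{A sharp bound for $\sigma>0$.} The integral over $E\cdot D\backslash U_E$ is the standard intertwining integral from the flag $D\subset L_0$ to the flag $E\subset E\oplus D$. It converges on $\mathfrak f$, since $\mu_2>0$ and $\mu_1+\mu_2=2\sigma>0$. It takes $\mathfrak f$ to a multiple of the corresponding function for the second flag. For that flag, $(1,g)$ has trivial component on $E$. Its component on $D$ is $a=\diag(t_1^{-1},\dots,t_r^{-1},1,\dots,1)$, up to compact factors. Hence, for every $\epsilon>0$,
\begin{equation}\label{sharp}
\CW(f_s,g)\ll|\det a|^{\mu_1+\frac{c+1}2}\,\Xi_c(a)\ll\Xi(g)\,d(g)^{-\sigma-\eta+\epsilon}.
\end{equation}

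\emph{A crude bound for $\sigma\geq-\frac12$.} We still have $\mu_2>0$. So $\beta_s$ converges, and it is bounded by the analogous spherical function $\mathfrak b$ for the flag $D\subset D\oplus E$. Moreover, $\beta_s$ is left equivariant under the abelian group $(D\oplus E)\cdot(D\oplus E)$. The character is given by a split quadratic form $q$ on $D\oplus E$, for which $D$ and $E$ are isotropic.

Using a Lagrangian complement of $D$, take $n(b)\in\GL(D\oplus E)$, with $b:D\to E$. Through $q$, view $b$ as a bilinear form on $D$. Write $b=b'+b''$, with $b'$ alternating and $b''$ symmetric. Then $n(b')$ lies in $\mathrm O(q)$, while $b''$ is a block of the transform of $q$ by $n(b)$. Differentiating along the abelian group (or, at a finite place, using smoothness), we get for every $N$
$$
\beta_s(n(b)(1,g))\ll(1+\|b''\|)^{-N}\,\|g\|^{C_N}\,\mathfrak b(n(b')n(b'')(1,g)).
$$
The Siegel parabolic subgroup of $\mathrm O(q)$ that stabilizes $D$ acts on $\mathfrak b$, on the left, by $|\det|^{\mu_1+\mu_2+c}=|\det|^{2\sigma+c}$. Its modulus character is $|\det|^{c-1}$, and $2\sigma+c\geq c-1$. So the integral over $b'$, which runs over the opposite unipotent radical, converges. It is $O((1+\|b''\|)^C\|g\|^C)$, with $C$ independent of $N$. Thus \eqref{iter} converges, and $\CW(f_s,g)\ll d(g)^{C'}$.

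\emph{Interpolation.} Apply the two constants theorem to the holomorphic function $\CW(f_s,g)$ on the region $|s|<\frac12$, $\re s<\epsilon$. Use \eqref{sharp} on the straight part of the boundary, and the crude bound on the arc. Seen from a point with $|s|\leq\epsilon$, the arc has harmonic measure $O(\epsilon)$. So \eqref{sharp} holds near $0$, with a loss of $d(g)^{O(\epsilon)}$. The loss is absorbed by starting from a slightly larger $\eta$.
\end{proof}

Since $\int_G\Xi^2d^{-\epsilon}<\infty$, assumption \eqref{hyp} now implies that the integral over $G(F_S)$ in \eqref{doubling} converges, and is holomorphic, on a connected open set containing $[\nu,\infty)$.

\section{Proof of Theorem \ref{main}: the doubling coefficient of the theta integral}

Take $j=2r$ and $\mathbb W_j=\mathbb W$, so that $s_j=\nu$. In this section $\Theta\in\Sigma_{2r}$ is smooth, $\theta\in\Sigma$ is $K$-finite, and both are fixed by $K^S$.

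Let $\CY$ be the variety of maps $y:E\to W^-\oplus W^+\oplus V$ with isotropic image, such that $\la d,y(e)\ra=\la d,y_0(e)\ra$ for all $d\in D$, $e\in E$. Identify $E$ with $V_1$. Then these maps are
\begin{equation}\label{Y}
y(w)=w^-+(tw)^-+(tw)^++Xw,\qquad\la Xw,Xw'\ra=\la w,w'\ra+\la tw,w'\ra+\la w,tw'\ra,
\end{equation}
with $t\in\mathrm{End}(V_1)$ and $X\in\Hom(V_1,V)$. The fiber $t=0$ is the variety $\CX=\Sp(V_2)\backslash\Sp(V)$ of isometric embeddings of $V_1$ in $V$. Let $X_1$ be the inclusion, and $y_1=y_0+X_1$.

Let $U'=U_D\cap\Sp(W^-\oplus W^+\oplus V)$. This group acts simply transitively on $\CY$, over $\BZ$. Its integral gauge form gives a measure $dy$ on $\CY$. The map $y\mapsto t$ is smooth over $\BZ$ along $\CX$. So $dy/dt$ is an invariant integral gauge form on $\CX$. It defines the Tamagawa measure on $\CX(\BA)$, and $\CX(\mathcal O_v)$ has volume $\prod_{i=n+1}^m\zeta_v(2i)^{-1}$ for $v\notin S$.

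Put $L_1=E\oplus y_1(E)$. Then $L_1^\perp/L_1=W^+\oplus V_2$, which we identify with $V$. By Lemma \ref{small} and Proposition \ref{tower}, $\Theta^{E,y_1}$ is the Shalika coefficient of the constant term $\Theta^{L_1}$. Its restriction to $\Sp(L_1^\perp/L_1)(\BA)$ is thus an element
$$
\lambda(\Theta)\in\Sigma .
$$
The map $\lambda$ is equivariant and nonzero. So its image contains every $K$-finite, $K^S$-fixed vector of $\Sigma$.

The next proposition is the multiplicative property of our kernels.

\begin{prop}\label{mult}
We have
\begin{multline*}
\int_{[G\times G]}I(\Theta,\theta)^{E,y_0}(g_1,g_2)\varphi_2(g_1)\overline{\varphi_1(g_2)}\,dg_1dg_2\\
=\prod_{i=n+1}^m\zeta^S(2i)^{-1}\int_{\CX(F_S)}\la T(\lambda(h\Theta),\varphi_1),T(h\theta,\varphi_2)\ra\,dh .
\end{multline*}
\end{prop}

\begin{proof}
The $\psi_{y_0}$-coefficient of $\Theta$ along $U_E\cap\Sp(\mathbb W)$ is $\sum_{X:E\to V}\Theta^{E,y_0+X}$. By Lemma \ref{small}, only $X\in\CX(F)$ occur. Unfolding gives
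$$
I(\Theta,\theta)^{E,y_0}(g_1,g_2)=\int_{\Sp(V_2)(F)\backslash\Sp(V)(\BA)}\Theta^{E,y_1}((g_1,g_2),h)\overline{\theta(h)}\,dh .
$$
Replace $h$ by $g_1h$, with $g_1$ acting on $V_1$. The resulting action of $g_1$ on $\mathbb W\oplus V$ is diagonal on $L_1$ and trivial on $L_1^\perp/L_1$. It therefore fixes the Shalika coefficient, and we get
$$
\int_{\CX(\BA)}\int_{[\Sp(V_2)]}\lambda(h\Theta)(g_2,h')\,\overline{(h\theta)(g_1,h')}\,dh'dh .
$$
For $v\notin S$, the invariance of $\Theta$ under $U_E(\mathcal O_v)$ forces $h^{-1}X_1$ to be integral. Also, $\Sp(V)(\mathcal O_v)$ is transitive on $\CX(\mathcal O_v)$. Integrating against $\varphi_2\overline{\varphi_1}$ gives the proposition.
\end{proof}

\begin{prop}\label{local}
For $g\in G(F_S)$,
$$
\CW(\Phi(\Theta,\theta),g)=\int_{\CX(F_S)}\la\Sigma(g)\lambda(h\Theta),h\theta\ra\,dh .
$$
\end{prop}

\begin{proof}
Replacing $\Theta$ by $(1,g)\Theta$, we may assume that $g=1$. For $p\in U'\rtimes\Sp(V)$, with image $\bar p\in\Sp(V)$, define
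$$
\lambda_y(\Theta)=\Sigma(\bar p)^{-1}\lambda(p\Theta),\qquad y=p^{-1}y_1 .
$$
This depends only on $y$. Indeed, the stabilizer of $y_1$ maps isomorphically onto $\Sp(V)$, compatibly with our identification of $L_1^\perp/L_1$ with $V$. For $u\in U_E$, we have
\begin{equation}\label{equiv}
\lambda_y(u\Theta)=\psi_y(u)\lambda_y(\Theta).
\end{equation}
Together with moderate growth, this shows that $\la\lambda_y(\Theta),\theta\ra$ decreases rapidly on $\CY(F_S)$.

Let $C$ be the group generated by $E\cdot E$, $E\cdot D$ and $U'$. Let $\psi_C$ be its character that equals $\psi_{y_0}$ on $E\cdot D$ and is trivial on $E\cdot E$ and $U'$. We compute the $\psi_C$-coefficient of $\Theta$ in two ways.

First, the characters of $[U_D]$ that extend $\psi_C|_{C\cap U_D}$ are given by maps $D\to E\oplus E^*$ whose $E^*$-component is a fixed isomorphism $y'$. Those with isotropic image form a simply transitive orbit of $(E\cdot E)(F)$. Second, the characters of $[U_E]$ that extend $\psi_C|_{C\cap U_E}$, and have isotropic image, are the elements of $\CY(F)$. They form a simply transitive orbit of $U'(F)$. Expand in Fourier series, apply Lemma \ref{small}, and unfold the remaining integration over $[E\cdot E]$, respectively $[U']$. We obtain
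\begin{equation}\label{exchange}
\int_{(E\cdot E)(\BA)}\Theta^{D,y'}(zx)\,dz=\int_{U'(\BA)}\Theta^{E,y_1}(ux)\,du .
\end{equation}
Take $x\in\Sp(V)(\BA)$. The integrand on the right then integrates to $\int_{\CY(\BA)}\lambda_y(\Theta)(x)dy$. Outside $S$, both integrands are supported on integral points, which have volume $1$. So we may replace $\BA$ by $F_S$ in both integrations.

By Lemma \ref{small}, $\Theta^{D,y'}$ is the Shalika coefficient of $\Theta^{L_0}$. Pairing \eqref{exchange} with $\theta$, we get, for the section $\Phi(\Theta,\theta)$,
$$
\beta_\nu(1)=\int_{\CY(F_S)}\la\lambda_y(\Theta),\theta\ra\,dy .
$$
In \eqref{iter}, take the lifts $n(b)=\exp b$ with $b\in E\otimes W^+$. Then $\psi_{y_0}(n(b))=1$. In the coordinates \eqref{Y}, $\psi_y(n(b))=\psi(\la b,t\ra)$, for the natural perfect pairing. By \eqref{equiv},
$$
\CW(\Phi(\Theta,\theta),1)=\int_b\int_{\CY(F_S)}\la\lambda_y(\Theta),\theta\ra\,\psi(\la b,t\ra)\,dy\,db .
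$$
The inner integral is the Fourier transform of the push-forward, under $t$, of a finite measure. It is integrable in $b$, by Proposition \ref{estimate}. Near $t=0$, the push-forward has a continuous density, given by integration over the fibers. Fourier inversion leaves the integral over $\CX(F_S)$. Finally, $\lambda_{y_0+h^{-1}X_1}(\Theta)=\Sigma(h)^{-1}\lambda(h\Theta)$.
\end{proof}

We now prove Theorem \ref{main}. Consider the following smooth functions on $\CX(F_S)$:
$$
B(h)=\la T(\lambda(h\Theta),\varphi_1),T(h\theta,\varphi_2)\ra,\qquad M_g(h)=\la\Sigma(g)\lambda(h\Theta),h\theta\ra .
$$
By \eqref{equiv}, averaging $\Theta$ over $(E\cdot V)(F_S)$ against a Schwartz function multiplies both by its Fourier transform, evaluated at $h^{-1}X_1$. In this way we can multiply them by any $\alpha\in C_c^\infty(\CX(F_S))$.

\emph{Convergence.} Put $\Psi(g)=\prod_{v\in S}\Xi(g_v)d(g_v)^{-\nu-\eta_v}$, with $\eta_v$ close to $\frac12-\vartheta_v$. Let $\alpha$ be supported near $X_1$, with a fixed component at the finite places. Propositions \ref{estimate} and \ref{local} give
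$$
\int\alpha M_g\ll\|\alpha\|_{C^N}\Psi(g)
$$
for some fixed $N$. The derivatives of $M_g$ along the Lie algebra of $\Sp(V)$ are sums of functions of the same form. They satisfy the same bound, with the same $N$. At the finite places, $M_g$ is invariant under an open subgroup independent of $g$. By Sobolev's lemma, $M_g(h)\ll\Psi(g)$, uniformly for $h$ near the identity. Choose $\Theta$ with $\lambda(\Theta)=\theta_1$, and $\theta=\theta_2$. Then \eqref{hyp} shows that $Z_S$ converges absolutely.

\emph{The formula.} Let $\Theta$ be $K$-finite, and take the section $f_s$ of Theorem \ref{SW}. It is a combination of standard sections with holomorphic coefficients, so \eqref{doubling} holds for it near $s=\nu$. The left side of \eqref{doubling} is holomorphic at $\nu$. By Proposition \ref{local}, the local integral on the right has the value
$$
Z(\Theta)=\int_{G(F_S)}\Big(\int_{\CX(F_S)}M_g(h)\,dh\Big)\overline{\la\pi(g)\varphi_1,\varphi_2\ra}\,dg .
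$$
This is continuous in $\Theta$. If we multiply $M_g$ by an approximate identity $\alpha$ at $X_1$, it tends to $Z_S$, by dominated convergence. Hence, if $Z_S\neq0$, then $Z(\Theta)\neq0$ for some $K$-finite $\Theta$. It follows that $L^S(s,\pi\times\tau)$ is holomorphic at $\nu+\frac12$.

Assume now that it is holomorphic there. Theorem \ref{SW}, Proposition \ref{mult} and \eqref{doubling} give
$$
\kappa\prod_{i=n+1}^m\zeta^S(2i)^{-1}\int_{\CX(F_S)}B(h)\,dh=\frac{L^S(\nu+\frac12,\pi\times\tau)}{b^S(\nu)}\,Z(\Theta).
$$
By continuity, this holds for all smooth $\Theta$. Insert $\alpha$, and let it tend to the Dirac measure at $X_1$. The result is \eqref{rallis}. \qed

\section{Proofs of Theorems \ref{classical} and \ref{nonvan}}

\begin{proof}[Proof of Theorem \ref{classical}]
Take $F=\mathbb Q$ and $S=\{\infty\}$. The forms $f,\CF,g$ generate irreducible cuspidal representations $\tau,\Sigma,\pi$, and $\Sigma$ is of type $\tau$ by \cite{Ik01}. Since $\ell>r$, the representation $\pi_\infty$ is in the discrete series, and \eqref{hyp} holds. Let $\theta,\varphi$ be the adelic forms attached to $\CF,g$.

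The volume of $\Sp_{2d}(\BZ)\backslash\mathfrak H_d$ is $v_d=2\prod_{i=1}^d\pi^{-i}\Gamma(i)\zeta(2i)$. Therefore
$$
\la\theta,\theta\ra=\frac{\la\CF,\CF\ra}{v_m},\qquad\la\varphi,\varphi\ra=\frac{\la g,g\ra}{v_r},\qquad\|T(\theta,\varphi)\|^2=\frac{\la\CF_g,\CF_g\ra}{v_nv_r^2}.
$$
The normalized matrix coefficient of $\theta$ restricts on $G(\mathbb R)$ to that of $\varphi$. Also $G(\BZ)\backslash G(\mathbb R)$ has volume $1$, and $-1$ acts trivially on $\mathfrak H_r$. Hence $Z_S=2v_r^{-1}J\,\la\theta,\theta\ra\la\varphi,\varphi\ra$, where $J$ is Hua's integral \cite[\S6]{Kl90}:
$$
J=\int_{\mathfrak H_r}\Big(\frac{4^r\det Y}{|\det(Z+iI)|^2}\Big)^\ell d\mu=\frac{2^{r^2+2r}\,\pi^{r(r+1)/2}}{\prod_{1\leq i\leq j\leq r}(2\ell-i-j)}.
$$
As $Z_S\neq0$, Theorem \ref{main} applies, and gives
\begin{equation}\label{finite}
\frac{\la\CF_g,\CF_g\ra}{\la\CF,\CF\ra\la g,g\ra}=\frac2\kappa\,J\prod_{i=n+1}^m\frac{\pi^i}{\Gamma(i)}\cdot\frac{L(k+\nu,\St(g)\otimes f)}{L(\ell,f)\prod_{i=\nu+1}^{\nu+r}L(2i-1,\Ad f)\zeta(2i)}.
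\end{equation}
The quotient of the gamma factors in \eqref{explicit} is
$$
\prod_{i=n+1}^m\Gamma_\BC(i)^{-1}\cdot\frac{\Gamma_\BC(\ell-r)}{\Gamma_\BC(\ell)}\prod_{i=1}^r\frac{\Gamma_\BC(2\ell-r-i)}{\Gamma_\BC(2\ell-2i)}
=2^{rn+\frac{r(r-1)}2}\prod_{i=n+1}^m\frac{\pi^i}{\Gamma(i)}\cdot2^{-\frac{r(r+1)}2}J .
$$
Substituting this in \eqref{finite} proves \eqref{explicit}.

The theorem of Katsurada and Kawamura \cite{KK15} states that
$$
\frac{\la\CF,\CF\ra}{\la h,h\ra}=2^{\alpha'}\Lambda(\ell,f)\,\tilde\xi(m)\prod_{i=1}^{m/2-1}\tilde\Lambda(2i+1,\Ad f)\,\tilde\xi(2i),
$$
with an integer $\alpha'$ depending only on $k$ and $m$. Multiplying this by \eqref{explicit} gives \eqref{ikeda}.
\end{proof}

For $r=1$ and $\nu=0$, the right side of \eqref{finite} is
$$
\frac{24\pi}{k}\cdot\frac{L(\frac12,\pi\times\tau)}{L(\frac32,\tau)L(1,\tau,\Ad)},
$$
in agreement with the combination of \cite{Ic05} and \cite{KS89}. If $\nu\geq1$ and $g$ satisfies the Ramanujan bound, the Euler product in \eqref{finite} converges absolutely, so that $\CF_g\neq0$. For other $g$, the theorem reduces the non-vanishing of $\CF_g$ to that of the $L$-value, which we do not decide here.

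\begin{proof}[Proof of Theorem \ref{nonvan}]
We show that $Z_S$, which is a product of local integrals, is not identically zero. At a real place, the lowest weight vectors give a positive integral, as above.

At a finite place, $\Sigma_v=\Ind(\chi_v\circ\det)$ \cite{IY20}, and $\chi_v$ is unitary \cite{B06}. Consider the open set of Lagrangians $\Lambda\subset V$ with $\Lambda\cap V_1=0$. Such a $\Lambda$ is given by the isotropic subspace $\Lambda_2=\Lambda\cap V_2$, of dimension $n-r$, and an anti-isometry from $\Lambda_2^\perp/\Lambda_2\subset V_2/\Lambda_2$ onto $V_1$. So this open set is a principal $G(F_v)$-bundle. Hence, for any compact open subgroup $K'\subset G(F_v)$, some $\theta_v$ supported in it has the characteristic function of $K'$ as its matrix coefficient on $G(F_v)$. If $K'$ fixes $\varphi_v\neq0$, the local integral is positive.

Theorem \ref{main} now applies to every sufficiently large $S$. All local $L$-factors outside $S$ are finite and nonzero at $\nu+\frac12$. So the lift of $\pi$ is nonzero exactly when $L^S(\nu+\frac12,\pi\times\tau)\neq0$. For $\nu\geq1$, this value is an absolutely convergent Euler product.
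\end{proof}

\begin{thebibliography}{CFGK21}
\bibitem[A20]{A20} H. Atobe, \emph{A theory of Miyawaki liftings: the Hilbert--Siegel case}, Math. Ann. 376 (2020); arXiv:1712.03624.
\bibitem[BPCZ22]{BPCZ22} R. Beuzart-Plessis, P.-H. Chaudouard, M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).
\bibitem[B06]{B06} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in: Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem[CFGK19]{CFGK19} Y. Cai, S. Friedberg, D. Ginzburg, E. Kaplan, \emph{Doubling constructions and tensor product $L$-functions: the linear case}, Invent. Math. 217 (2019).
\bibitem[CFGK21]{CFGK21} Y. Cai, S. Friedberg, D. Gourevitch, E. Kaplan, \emph{The generalized doubling method: $(k,c)$ models}, arXiv:2109.11309.
\bibitem[GQT14]{GQT14} W. T. Gan, Y. Qiu, S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
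\bibitem[G03]{G03} D. Ginzburg, \emph{A construction of CAP representations in classical groups}, Int. Math. Res. Not. (2003).
\bibitem[GS24]{GS24} D. Ginzburg, D. Soudry, \emph{A new regularized Siegel--Weil type formula, part I}, Geom. Funct. Anal. 34 (2024); arXiv:2207.12818.
\bibitem[IKK23]{IKK23} T. Ibukiyama, H. Katsurada, H. Kojima, \emph{Period of the Ikeda--Miyawaki lift}, arXiv:2311.07848.
\bibitem[Ic05]{Ic05} A. Ichino, \emph{Pullbacks of Saito--Kurokawa lifts}, Invent. Math. 162 (2005).
\bibitem[Ik01]{Ik01} T. Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. 154 (2001).
\bibitem[Ik06]{Ik06} T. Ikeda, \emph{Pullback of the lifting of elliptic cusp forms and Miyawaki's conjecture}, Duke Math. J. 131 (2006).
\bibitem[IY20]{IY20} T. Ikeda, S. Yamana, \emph{On the lifting of Hilbert cusp forms to Hilbert--Siegel cusp forms}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
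\bibitem[It23]{It23} N. Ito, \emph{On the formula for the norms of Miyawaki lifts}, arXiv:2311.08209.
\bibitem[JLR99]{JLR99} H. Jacquet, E. Lapid, J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).
\bibitem[KK15]{KK15} H. Katsurada, H. Kawamura, \emph{Ikeda's conjecture on the period of the Duke--Imamo\u{g}lu--Ikeda lift}, Proc. Lond. Math. Soc. 111 (2015).
\bibitem[Kl90]{Kl90} H. Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge Univ. Press, 1990.
\bibitem[KS89]{KS89} W. Kohnen, N.-P. Skoruppa, \emph{A certain Dirichlet series attached to Siegel modular forms of degree two}, Invent. Math. 95 (1989).
\bibitem[KR88]{KR88} S. Kudla, S. Rallis, \emph{On the Weil--Siegel formula}, J. Reine Angew. Math. 387 (1988).
\bibitem[KR94]{KR94} S. Kudla, S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
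\bibitem[LM20]{LM20} E. Lapid, Z. Mao, \emph{Local Rankin--Selberg integrals for Speh representations}, Compos. Math. 156 (2020).
\bibitem[MW89]{MW89} C. M\oe glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem[MW95]{MW95} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Z22]{Z22} M. Zydor, \emph{Periods of automorphic forms over reductive subgroups}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\end{thebibliography}

\end{document}
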